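# Efficient inference for the extremes of a time series: a Szegő formula for the information bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact local asymptotic minimax risk for estimating the extremogram, the extremal index, cluster size probabilities and the tail index of a regularly varying β-mixing time series. The variance of the usual estimator is the arithmetic mean of an explicit spectral function. The efficiency bound is its geometric mean. We construct estimators that attain the bound and multiplier bootstrap intervals of asymptotically minimal length. We also find the exact cost of removing second-order bias. The lower bound holds for all estimators based on the whole sample and requires no Markov or other model structure.

## 1. Introduction

**Known results.** Davis and Mikosch (2009) and Drees and Rootzén (2010) proved asymptotic normality of the empirical extremogram and of empirical cluster functionals. Davis, Mikosch and Cribben (2012) and Drees (2015) justified bootstrap confidence regions.

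Later work looked for better estimators. Disjoint blocks, sliding blocks and runs estimators turned out to have the same asymptotic variance (Drees and Neblung 2021; Cissokho and Kulik 2021, 2022). Comparisons within other families found no uniform winner (Bücher and Jennessen 2020; Drees, Janßen and Neblung 2021). Several thresholds were combined to reduce bias by Drees (2011), and to reduce variance by Sun and Samorodnitsky (2019).

Lower bounds are available for independent observations (Drees and Huang 1998; Drees 2001; Beirlant, Bouquiaux and Werker 2006). To my knowledge, no efficiency bound has been established for serially dependent extremes. It has therefore been unknown how far any of these procedures is from optimal.

**What is new.** Let
$$\kappa(d\lambda)=\frac{d\lambda}{2\pi(1/4+\lambda^2)},$$
a probability measure on $\mathbb R$. To each scalar parameter we attach a function $D\ge0$. For the extremal index $\theta$ of a series with tail index $\alpha$ and cluster shape $Q$, it is
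$$D(\lambda)=\theta\,E\Big|1-\theta\sum_j|Q_j|^{\alpha(1/2+i\lambda)}\Big|^2 .$$
The usual estimators have asymptotic variance $V_{\rm emp}=\int D\,d\kappa$. We prove that the efficiency bound is
$$\boxed{V_*=\exp\int\log D\,d\kappa}$$
and that it is attained. The usual estimators are thus efficient exactly when $D$ is constant, and their efficiency can be arbitrarily small. We also treat vector parameters, non-negligible bias and the tail index.

The main technical step is Proposition 4. It constructs stationary, mixing, locally asymptotically normal perturbations of a general mixing process.

## 2. Setting and results

### 2.1 The parameters

Let $(X_t)_{t\in\mathbb Z}$ be a stationary sequence in $\mathbb R^d$ with law $P$ and β-mixing coefficients $\beta(\cdot)$. Assume it is regularly varying with index $\alpha$ and tail process $Y$. That is, given $|X_0|>u$, the finite-dimensional distributions of $X/u$ converge to those of $Y$ (Basrak and Segers 2009).

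Fix thresholds $u_n\to\infty$ and integers $l=l_n\to\infty$ and $r=r_n$. Put
$$v(u)=P(|X_0|>u),\qquad v_n=v(u_n),\qquad k=nv_n,\qquad u_n(x)=u_ne^{x/\alpha}.$$
We observe $X_{1-l},\dots,X_{n+l}$ and assume:

**(A1)** $l=o(r)$, $r=o(\sqrt k)$, $rv_n\to0$ and $n^{12}\beta(l)\to0$.

**(A2)** $\displaystyle\lim_{m\to\infty}\limsup_n\sup_{u\ge u_n}\sum_{m<j\le r}P(|X_j|>u\mid |X_0|>u)=0$.

These hold for the geometrically ergodic models of Kulik, Soulier and Wintenberger (2019), with $l$ of order $\log n$ and suitable $r$, whenever $\log^2n\ll k\ll n/\log n$.

Call a Borel set $\mathcal C\subset\{y\in(\mathbb R^d)^{\mathbb Z}:|y_0|>1\}$ *admissible* if:

- $c\,\mathcal C\subset\mathcal C$ for $c\ge1$;
- membership depends only on $(y_j1\{|y_j|>1\})_j$;
- for all $c>0$, $j$ and $m$, the map $y\mapsto1_{\mathcal C}\big((cy_{j+i}1\{|i|\le m\})_i\big)$ is a.s. continuous at $Y$.

An *admissible function* is a finite linear combination of indicators of such sets. One example is $\chi(y)=1\{|y_0|>1\}$. The parameter is
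$$\psi=\psi(P)=Ef(Y)/Eg(Y)\in\mathbb R^p .$$
Here $f,g$ have admissible components, $0\le f\le g\le1$ and $Eg(Y)>0$. Products and ratios of vectors are taken coordinatewise. The main examples are:

- **Extremogram:** $f=1\{y_0\in A,\,y_h\in B\}$ and $g=1\{y_0\in A\}$, for continuity sets $A,B\subset\{|\cdot|>1\}$ stable under multiplication by $c\ge1$.
- **Extremal index:** $f=\chi\cdot1\{\sup_{j\ge1}|y_j|\le1\}$ and $g=\chi$.
- **Cluster size probabilities:** $g=\chi\cdot1\{\sup_{j\ge1}|y_j|\le1\}$ and $f=g\cdot1\{\#\{j:|y_j|>1\}=i\}$.

For admissible $a$, write $a_t(u)=a\big((u^{-1}X_{t+j}1\{|j|\le l\})_j\big)$. The pre-asymptotic parameter is $\psi_n(u)=Ef_0(u)/Eg_0(u)$, with $0/0=0$. The usual estimator is
$$\hat\psi(u)=\sum_{t=1}^nf_t(u)\Big/\sum_{t=1}^ng_t(u).$$

### 2.2 The model

Fix $q\ge0$ and distinct numbers $\rho_1,\dots,\rho_q>0$. Primes mark quantities computed under another law $P'$, and $\beta'_n$ is the mixing coefficient of the observed stretch under $P'$. Let $\mathcal P_n(\varepsilon)$ be the set of stationary, regularly varying laws $P'$ for which $\psi(P')$ is defined and the following hold.

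**(M1)** $(n/r)\,\beta_n'(\lceil\varepsilon r\rceil)\le\varepsilon$.

**(M2)** $|P'(A)-P(A)|\le\varepsilon P(A)+n^{-2}$ for every event $A$ depending on $3r$ consecutive coordinates.

**(M3)** For some vectors $c_i$ with $|c_i|\le\varepsilon$, and all $u\ge u_n$,
$$\Big|\psi_n'(u)-\psi(P')-\sum_{i=1}^qc_i\big(v'(u)/v_n\big)^{\rho_i}\Big|\le\frac{\varepsilon}{\sqrt{nv'(u)}} .$$

Condition (M1) is the usual mixing condition, and (M2) localizes at $P$. For $q=0$, (M3) says that the bias is small compared with the standard error at every threshold above $u_n$. For $q\ge1$ it allows a much larger bias of second-order form. We assume that $P$ belongs to the model:

**(A3)** For each $\varepsilon>0$, $P$ satisfies (M3) for all large $n$.

### 2.3 The bound

By (A2), $\sum_jP(|Y_j|>1)=\sum_jE\big((|Y_j|/|Y_0|)^\alpha\wedge1\big)<\infty$, so $Y_j\to0$ a.s. Let $\theta>0$ be the probability that $|Y_j|$ first attains its maximum at $j=0$. This is the extremal index defined above. Let $Q$ have the law of $Y/|Y_0|$ given that event. For measurable $F\ge0$ vanishing on $\{|y_0|\le1\}$,
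$$EF(Y)=\theta\int_0^\infty E\tilde F(y)\,e^{-y}dy,\qquad \tilde F(y):=\sum_jF(e^{y/\alpha}Q_{j+\cdot}) \tag{1}$$
(Planinić and Soulier 2018, Section 3). Note that $\tilde F(y)=0$ for $y\le0$. By (1),
$$\theta\int_0^\infty E\tilde\chi(y)^2e^{-y}dy=\sum_jP(|Y_j|>1)<\infty .$$

Put $\varphi=(f-\psi g)/Eg(Y)$. For $z=\frac12+i\lambda$, define
$$\Phi(z)=z\int_0^\infty e^{-zy}\tilde\varphi(y)\,dy,\qquad D(\lambda)=\theta\,E[\Phi(z)\Phi(z)^*],\qquad V_{\rm emp}=\int D\,d\kappa .$$
The first integral is a Fourier transform in $L^2$. The same transform of $\tilde\chi$ is $\sum_j|Q_j|^{\alpha z}$, and we interpret this series in that sense.

**(A4)** $\int\log\det D\,d\kappa>-\infty$. Moreover, every point near $\psi$ equals $\psi(R)$ for some finitely dependent, regularly varying stationary law $R$.

For $p=1$ the first requirement is just $V_{\rm emp}>0$ (Lemma 1). The second excludes boundary values. For example, moving maxima realize every extremal index in $(0,1)$, and every lag-$h$ tail dependence coefficient in $(0,1)$.

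The map $z\mapsto1-1/z$ sends $\{\Re z>1/2\}$ onto the unit disc, $1$ to $0$, and $\kappa$ to the uniform law on the circle. Let $H^2$ be the Hardy space of the disc, transported by this map.

We use the Szegő factorization theorem (for matrices, see Wiener and Masani 1957; Helson and Lowdenslager 1958). Under (A4), it gives $D=\Gamma\Gamma^*$ for a matrix function $\Gamma\in H^2$ with two properties:

- $|\det\Gamma(1)|^2=\exp\int\log\det D\,d\kappa$;
- the functions $\pi(1-1/z)\Gamma(z)$, with $\pi$ a row of polynomials, are dense among rows in $H^2$.

Define
$$V_*=\Gamma(1)\Gamma(1)^*\prod_{i=1}^q\Big(1+\frac1{\rho_i}\Big)^2. \tag{2}$$
For $p=1$ this is $\prod_i(1+1/\rho_i)^2\exp\int\log D\,d\kappa$.

### 2.4 The estimator

For $J>q$, take the grid $x_j=j2^{-J}$, $1\le j\le J2^J$. Let $\hat u_j$ be the $\lceil ke^{-x_j}\rceil$-th largest of $|X_1|,\dots,|X_n|$. Put $\hat\psi_j=\hat\psi(\hat u_j)$ and $\hat\pi_j=k^{-1}\sum_{t=1}^n\chi_t(\hat u_j)$.

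Split $\{1,\dots,n\}$ into blocks of length $r$, the last possibly shorter. Let $F_{ij}$ and $G_{ij}$ be the sums of $f_t(\hat u_j)$ and $g_t(\hat u_j)$ over block $i$. Set
$$U_{ij}=\sqrt k\,\frac{F_{ij}-\hat\psi_jG_{ij}}{\sum_{i'}G_{i'j}},\qquad \hat K_{jj'}=\sum_iU_{ij}U_{ij'}^\top .$$
Let the $p\times p$ matrices $\hat w_j$ be the generalized least squares weights. They minimize $\sum_{j,j'} w_j\hat K_{jj'}w_{j'}^\top$ subject to $\sum_jw_j=I$ and $\sum_jw_j\hat\pi_j^{\rho_i}=0$ for $i\le q$. Define
$$T_{n,J}=\sum_j\hat w_j\hat\psi_j,\qquad T^*_{n,J}=\sum_j\hat w_j\frac{\sum_i(1+\xi_i)F_{ij}}{\sum_i(1+\xi_i)G_{ij}},$$
with value $0$ when undefined. As in Drees (2015), the multipliers $\xi_i$ are i.i.d. with mean 0 and variance 1, independent of the data.

### 2.5 Main theorems

A *loss* is a bounded function $\ell\ge0$ whose sublevel sets are closed, convex and symmetric.

**Theorem 1.** *Assume (A1)–(A4). There is a sequence $\varepsilon_n^0\to0$ such that the following hold for $\mathcal P_n=\mathcal P_n(\varepsilon_n)$ whenever $\varepsilon_n^0\le\varepsilon_n\to0$.*

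**(a) Lower bound.** *For all estimators $T_n$ and every loss $\ell$,*
$$\liminf_n\sup_{P'\in\mathcal P_n}E'\ell\big(\sqrt k\,(T_n-\psi(P'))\big)\ge\int\ell\,dN(0,V_*).$$
*If $\sqrt k(T_n-\psi(P_n))$ has the same limit law along all sequences $P_n\in\mathcal P_n$, then that law is the convolution of $N(0,V_*)$ with a probability measure.*

**(b) Attainment.** *For fixed $J$, $\sqrt k(T_{n,J}-\psi(P'))\Rightarrow N(0,V_J)$ uniformly in $P'\in\mathcal P_n$, where $V_J\downarrow V_*$ as $J\to\infty$. If $J_n\to\infty$ slowly enough, then $\hat T_n=T_{n,J_n}$ has the uniform limit $N(0,V_*)$. It attains equality in (a) for every loss.*

**(c) Bootstrap.** *The conditional law of $\sqrt k(T^*_{n,J}-T_{n,J})$ converges in probability to the corresponding limit in (b), uniformly over $\mathcal P_n$. This holds for fixed $J$ and for $J=J_n$.*

Consequently, for $c\ne0$, the symmetric bootstrap interval around $c^\top\hat T_n$ has asymptotically exact coverage for $c^\top\psi(P')$, uniformly over $\mathcal P_n$. At level $1-\eta$, its half-length times $\sqrt k$ tends to $z_{1-\eta/2}(c^\top V_*c)^{1/2}$, where $z_{1-\eta/2}$ is the normal quantile.

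No uniformly valid interval has a rescaled half-length bounded by a smaller constant $t$ with probability tending uniformly to one. To see this, apply (a) to its midpoint with $\ell(x)=1\{|c^\top x|>t\}$.

For the tail index, replace (M3) by

**(M3′)** $|v'(cu)/v'(u)-c^{-\alpha(P')}|\le\varepsilon(nv'(u))^{-1/2}$ for all $u\ge u_n$ and $1\le c\le2$.

**Theorem 2.** *Assume (A1)–(A3), with (M3′) in place of (M3). For estimating $\alpha$, Theorem 1(a) holds with*
$$V_*=\alpha^2\exp\int\log D_\chi\,d\kappa,\qquad D_\chi(\lambda)=\theta\,E\Big|\sum_j|Q_j|^{\alpha(1/2+i\lambda)}\Big|^2 .$$
*There is an estimator with uniform limit $N(0,V_*)$ whose multiplier bootstrap is uniformly consistent.*

For comparison, the Hill estimator has asymptotic variance $\alpha^2\sum_jP(|Y_j|>1)=\alpha^2\int D_\chi\,d\kappa$ under its usual conditions (see Hsing 1991).

**Examples** ($q=0$). Let $0<a<1$. Two-term moving maxima have $(|Q_j|^\alpha)=(1,a)$ and $\theta=1/(1+a)$. An AR(1) series has $(|Q_j|^\alpha)=(1,a,a^2,\dots)$ and $\theta=1-a$. The identity $|a^z-a|=\sqrt a\,|1-a^z|$ on $\Re z=1/2$ gives the following factorizations.

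| Series and parameter | $\Gamma(z)$ | Usual variance | Bound $V_*$ |
|---|---|---|---|
| Moving maxima, extremal index | $\sqrt{\theta^3a}\,(1-a^z)$ | $\theta^3a(1-a)$ | $\theta^3a(1-a)^2$ |
| AR(1), extremal index | $\sqrt{a(1-a)}$ | $a(1-a)$ | $a(1-a)$ |
| AR(1), extremogram of the modulus at lag 2 | $a\sqrt{1-a}\,(1+a^z)$ | $a^2(1-a)(1+3a)$ | $a^2(1-a)(1+a)^2$ |
| AR(1), tail index | $\alpha\sqrt{1-a}/(1-a^z)$ | $\alpha^2(1+a)/(1-a)$ | $\alpha^2/(1-a)$ |

In the first row the usual estimators have efficiency $1-a$, which can be arbitrarily small. With Pareto innovations, $\psi_n(u)-\theta=O(lv(u))$ in that example. Hence all assumptions hold for $k\approx\sqrt n$, $l\approx\log n$ and $r\approx n^{1/8}$.

**Scope.** We treat $k$ and the $\rho_i$ as given. The rate of $J_n$ comes from a diagonal argument, whereas $T_{n,J}$ is explicit for each $J$. The model restricts the bias only of the $p$ parameters under study. Further assumptions, such as a Markov structure, define smaller models whose bounds may be lower.

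Below, $C$ denotes constants independent of $n$, and $\|\cdot\|$ is the total variation norm of a measure. We repeatedly use one consequence of β-mixing (Eberlein 1984). The joint law of $m$ stretches at mutual distance at least $l$ is within $2m\beta(l)$ of the product of their laws.

## 3. The Gaussian problem

Let $\mathbb G(a,x)$, for admissible $a$ and $x\ge0$, be a centred Gaussian process with covariance
$$\gamma(a,x;a',x')=\sum_jE\big[a(e^{-x/\alpha}Y)\,a'(e^{-x'/\alpha}Y_{j+\cdot})\big]=\theta\int_0^\infty E[\tilde a(y-x)\tilde a'(y-x')]e^{-y}dy .$$
The second equality is (1). Put $Z(x)=e^x\mathbb G(\varphi,x)$ and $e_x(z)=e^{x(1-z)}$. The Fourier transform of $y\mapsto e^{x-y/2}\tilde\varphi(y-x)$ is $e_x(z)\Phi(z)/z$. Plancherel's theorem therefore gives
$$K(x,x'):=\operatorname{Cov}(Z(x),Z(x'))=\int e_x\overline{e_{x'}}\,D\,d\kappa. \tag{3}$$
In particular $K(x,x)=e^xV_{\rm emp}$, and $Z$ is continuous in $L^2$. Since $D$ is positive definite a.e., the block matrix $(K(x_j,x_{j'}))$ is positive definite.

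Let $w_j$ be the generalized least squares weights for this matrix, under the constraints $\sum_jw_j=I$ and $\sum_jw_je^{-\rho_ix_j}=0$. The constraints have full rank because the grid points $1,\dots,q+1$ give a Vandermonde matrix. Define
$$V_J=\operatorname{Cov}\Big(\sum_jw_jZ(x_j)\Big),\qquad S^J=V_J^{-1}\sum_jw_jZ(x_j).$$

**Lemma 1.**

1. *$V_J\downarrow V_*$. For $q=0$, $V_*=V_{\rm emp}$ if and only if $D$ is a.e. constant.*
2. *$S^J$ converges in $L^2$ to a vector $S^\infty$ with covariance $V_*^{-1}$. For some matrices $M_i$,*
$$\operatorname{Cov}(Z(x),S^\infty)=I+\sum_iM_ie^{-\rho_ix}\quad\text{for all }x\ge0. \tag{4}$$
3. *For $p=1$, $V_{\rm emp}>0$ implies $\int\log D\,d\kappa>-\infty$.*

*Proof.* (1) The grids are nested, so $V_J$ decreases. Fix a complex row vector $c$. By (3) and the Gauss–Markov theorem, $cV_Jc^*$ is the minimum of $\int|W\Gamma|^2d\kappa$ over rows $W$ in the span of the $e_{x_j}$ that satisfy
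$$W(1)=c,\qquad W(1+\rho_i)=0\quad(i\le q). \tag{5}$$
The Blaschke product $B(z)=\prod_i(1+\rho_i-z)/(z+\rho_i)$ has modulus one on the boundary, and $B(1)=\prod_i\rho_i/(1+\rho_i)$. Since $W\Gamma/B\in H^2$,
$$\int|W\Gamma|^2d\kappa\ge|c\,\Gamma(1)|^2/B(1)^2=cV_*c^* .$$

Conversely, choose rows of polynomials $\pi$ with $\pi(1-1/z)\Gamma(z)\to c\,\Gamma(1)$ in $H^2$. Evaluation at $z=1$ gives $\pi(0)\to c$, so after adjusting the constant terms we may assume $\pi(0)=c$. Then $W=\pi(1-1/z)B(z)/B(1)$ satisfies (5), and $\int|W\Gamma|^2d\kappa\to cV_*c^*$.

Each such $W$ is rational and bounded at infinity, with poles in $\{0,-\rho_1,\dots,-\rho_q\}$. By partial fractions,
$$W(z)=W(\infty)+\int_0^\infty e_x(z)\,h(x)\,dx,$$
where $h$ is continuous and bounded by a polynomial times $e^{-x}$. Replace the integral by its Riemann sum on the $J$-th grid, and replace the constant by $W(\infty)e_{x_1}$. Since $|e_x|\le e^{x/2}$, these approximations converge boundedly and pointwise on $\Re z\ge1/2$. Changes of size $o(1)$ in the coefficients at $x=1,\dots,q+1$ restore (5). Dominated convergence now gives $V_J\to V_*$.

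For $q=0$ we have $V_{\rm emp}-V_*=\int(\Gamma-\Gamma(1))(\Gamma-\Gamma(1))^*d\kappa$. If this vanishes, $D$ is constant. If $D$ is constant, we can take $\Gamma=D^{1/2}$, and it vanishes.

(2) The normal equations give $\operatorname{Cov}(Z(x_j),S^J)=I+\sum_iM_{J,i}e^{-\rho_ix_j}$ on the $J$-th grid. For $J\le J'$, the constraints then give $\operatorname{Cov}(S^J,S^{J'})=V_J^{-1}$. Hence $\operatorname{Cov}(S^{J'}-S^J)=V_{J'}^{-1}-V_J^{-1}$, and $(S^J)$ is Cauchy. Evaluation at $x=1,\dots,q+1$ shows that the $M_{J,i}$ converge. Thus (4) holds at positive dyadic $x$, and by continuity at all $x\ge0$.

(3) For some event $A$, the function $y\mapsto E[1_A\tilde\varphi(y)]$ is nonzero in $L^2(e^{-y}dy)$. By the Paley–Wiener theorem, $E[1_A\Phi]$ is then a nonzero element of $H^2$, so its log-modulus is $\kappa$-integrable. Finally, $D\ge\theta|E[1_A\Phi]|^2$. ∎

## 4. Attainment and the bootstrap

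This section uses the blocking method of Drees and Rootzén (2010) and Drees (2015). Let $N_\Delta(u)=\sum_{t\in\Delta}\chi_t(u)$ and $N_\Delta=N_\Delta(u_n)$.

**Lemma 2.** *The following hold under $P$, for admissible $a,a'$ and large $n$.*

1. *For intervals with $|\Delta|\le3r$, $EN_\Delta(u)^2\le Crv(u)$ for all $u\ge u_n$. Moreover,*
$$\eta_L:=\limsup_n\max_{|\Delta|\le3r}\frac{E[N_\Delta^21\{N_\Delta>L\}]}{rv_n}\to0\quad(L\to\infty).$$
2. *$Ea_0(u)/v(u)\to Ea(Y)$ uniformly in $u\ge u_n$.*
3. *Uniformly in $x,x'\ge0$, $\sum_{|j|\le3n}|\operatorname{Cov}(a_0(u_n(x)),a'_j(u_n(x')))|\le Cv_n$. For fixed $x,x'$ and intervals with $n\ge|\Delta|\to\infty$,*
$$\operatorname{Cov}\Big(\sum_{t\in\Delta} a_t(u_n(x)),\sum_{t\in\Delta} a'_t(u_n(x'))\Big)=|\Delta|v_n\big(\gamma(a,x;a',x')+o(1)\big).$$

*Proof.* (1) Splitting $\Delta$ into three parts reduces the claim to $|\Delta|\le r$. With $N^\circ=N_{[-r,r]}(u)$, stationarity gives
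$$E[N_\Delta(u)^21\{N_\Delta(u)>L\}]\le rv(u)\,E[N^\circ1\{N^\circ>L\}\mid|X_0|>u].$$
Now $N^\circ\le2m+1+N'$, where $N'$ counts the exceedances with $m<|j|\le r$. By (A2), the conditional mean of $N'$ is uniformly small for large $m$. Taking $L=0$ gives the first claim. For $L\ge4m+2$ we have $N^\circ1\{N^\circ>L\}\le2N'$, which gives the second.

(2) By (A2), reducing the window in $a_0(u)$ from $l$ to a large fixed $m$ changes it with probability at most a small multiple of $v(u)$. For fixed $m$, apply regular variation and the continuity condition. Then let $m\to\infty$, using $Y_j\to0$.

(3) The same argument shows that the $j$-th covariance divided by $v_n$ tends to the $j$-th term of $\gamma$. The terms with $m<|j|\le r$ have a small total, by (A2) and $rv_n\to0$. Those with $r<|j|\le3n$ total at most $Cn\beta(l)=o(v_n)$. The bounds are uniform because $|a_t(u_n(x))|\le C\chi_t(u_n)$. ∎

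**Lemma 3.** *Let $P_n$ be stationary laws satisfying (M1) and (M2) with $\varepsilon_n\to0$. Under $P_n$, the processes*
$$\mathbb G_n(a,x)=k^{-1/2}\sum_{t=1}^n\big(a_t(u_n(x))-E_na_t(u_n(x))\big)$$
*converge weakly to a continuous version of $\mathbb G$, locally uniformly in $x\ge0$ and jointly for finitely many $a$. If $A_i(x),A_i'(x)$ are the sums of $a_t(u_n(x)),a'_t(u_n(x))$ over block $i$, then*
$$k^{-1}\sum_iA_i(x)A_i'(x')\to\gamma(a,x;a',x')$$
*locally uniformly in probability.*

*Proof.* If $F$ depends on $3r$ consecutive coordinates and $|F|\le Cr^2$, then (M2) gives $|E_nF-EF|\le\varepsilon_nE|F|+o(v_n)$. So the block moment estimates of Lemma 2 at the levels $u_n(x)$ carry over to $P_n$. In particular,
$$E_na_0(u_n(x))/v_n\to e^{-x}Ea(Y)\quad\text{locally uniformly.} \tag{6}$$
Each block sum is at most $Cr=o(\sqrt k)$ in modulus, so the last block can be ignored.

Remove the last $\lceil\varepsilon_nr\rceil+2l$ terms from each block. By (M1), the remaining long pieces are asymptotically independent in total variation. The same holds for the removed short pieces. The normalized sum of independent short pieces has variance $o(1)$. Lindeberg's theorem for the long pieces, together with Lemma 2(3), gives convergence of the finite-dimensional distributions.

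For the remaining claims we may take $a,a'$ to be indicators of admissible sets, so that $A_i$ and $A'_i$ are nonincreasing. By treating odd and even blocks separately, we may also take the blocks to be independent. By (6) and Lemma 2(1),
$$E_n(A_i(x)-A_i(x'))^2\le rv_n\big(L|x-x'|+\eta_L+o(1)\big)$$
locally uniformly, for every $L$. Further, with $\Sigma(x)=k^{-1}\sum_iA_i(x)^2$,
$$k^{-1}\sum_i(A_i(x)-A_i(x'))^2\le|\Sigma(x)-\Sigma(x')|.$$
So the random $L^2$ covering numbers at radius $\epsilon$ are at most $1+\Sigma(0)/\epsilon^2$, and $\Sigma(0)$ is bounded in probability.

These are the Lindeberg, continuity and entropy conditions of Theorem 2.11.1 of van der Vaart and Wellner (1996), which yields asymptotic equicontinuity. The suprema there are measurable after completion, since $A_i$ is jointly measurable in $x$ and the data.

Finally, $k^{-1}\sum_iA_i(x)A'_i(x')$ has mean $\gamma+o(1)$. Its odd and even halves, taken with independent blocks, have variance $O(r^2/k)\to0$. Monotonicity and the continuity of $\gamma$ make the convergence locally uniform. ∎

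**Proof of Theorem 1(b) and (c).** Take any $\varepsilon_n\to0$ and any $P_n\in\mathcal P_n(\varepsilon_n)$, and fix $J$. Primes refer to $P_n$.

By Lemma 3 and (6), $\hat x_j:=\alpha\log(\hat u_j/u_n)\to x_j>0$ and $\hat\pi_j\to e^{-x_j}$ in probability. Hence, jointly in $j$,
$$\sqrt k\big(\hat\psi_j-\psi_n'(\hat u_j)\big)=\frac{\mathbb G_n(f,\hat x_j)-\psi_n'(\hat u_j)\mathbb G_n(g,\hat x_j)}{k^{-1}\sum_tg_t(\hat u_j)}\Rightarrow Z(x_j).$$
Also $v'(\hat u_j)/v_n=\hat\pi_j-k^{-1/2}\mathbb G_n(\chi,\hat x_j)$. Since $|c_i|\le\varepsilon_n$, (M3) gives
$$\psi_n'(\hat u_j)=\psi(P_n)+\sum_ic_i\hat\pi_j^{\rho_i}+o_{P_n}(k^{-1/2}).$$
Lemma 3 gives $\hat K_{jj'}\to K(x_j,x_{j'})$, so $\hat w_j\to w_j$. The constraints on $\hat w$ cancel the terms containing $c_i$ exactly. Thus $\sqrt k(T_{n,J}-\psi(P_n))\Rightarrow N(0,V_J)$.

The $j$-th bootstrap ratio minus $\hat\psi_j$, multiplied by $\sqrt k$, equals
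$$\sum_i\xi_iU_{ij}\Big/\Big(1+\frac{\sum_i\xi_iG_{ij}}{\sum_iG_{ij}}\Big).$$
The denominator has conditional mean one and conditional variance $O_{P_n}(1/k)$. The numerators have conditional covariance $\hat K$, and $\max_i|U_{ij}|=O_{P_n}(r/\sqrt k)\to0$. The conditional Lindeberg theorem proves (c) for fixed $J$.

The sequence $P_n$ was arbitrary, so both limits hold uniformly over $\mathcal P_n$ in the bounded Lipschitz metric. Lemma 1(1) and a diagonal argument give the claims for $J_n$. The risks converge because a loss is bounded and Lebesgue-a.e. continuous. ∎

## 5. Stationary perturbations of a mixing process

From now on $\mathbb G_n$ is centred under $P$. Let $S_n$ be a vector whose components are fixed finite linear combinations of variables $\mathbb G_n(a,x)$. Let $S$ be its Gaussian limit and $\Sigma=\operatorname{Cov}(S)$.

**Proposition 4.** *Assume (A1) and (A2), and fix $s_0<\infty$. For $|s|\le s_0$, let $R_{n,s}$ be arbitrary finitely dependent, regularly varying stationary laws. For large $n$ there are finitely dependent stationary laws $P_{n,s}$, regularly varying with the same tail process as $R_{n,s}$, with the following properties uniformly in $|s|\le s_0$.*

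1. *For each $\varepsilon>0$, (M1) and (M2) hold for large $n$.*
2. *On the observed stretch, $\log(dP_{n,s}/dP)=s^\top S_n-\frac12s^\top\Sigma s+o_P(1)$.*
3. *For admissible $a$, locally uniformly in $x\ge0$,*
$$nk^{-1/2}(E_{n,s}-E)\,a_0(u_n(x))\to\operatorname{Cov}(\mathbb G(a,x),S)\,s .$$
4. *For admissible $a$ and every $c>0$,*
$$\lim_{\bar x\to\infty}\limsup_n\ \sup_{u\ge u_n(\bar x),\ nv(u)\ge c}\ \frac{n\,|(E_{n,s}-E)a_0(u)|}{\sqrt{nv(u)}}=0 .$$

Tilting $P$ by $\exp(s^\top S_n)$ would not preserve stationarity, and β-mixing does not control the moments of such a tilt. We instead tilt on randomly placed blocks and keep the part of the law on which the blocks are independent. We then restore exact stationarity.

*Proof.* Write $S_n=k^{-1/2}\sum_{t=1}^n(H_t-EH_t)$. Here $H_t$ depends on $X_{t-l},\dots,X_{t+l}$, and $|H_t|\le C\chi_t(u_n)$. Put $\delta=n\beta(l)=o(n^{-11})$.

**Step 1: random blocks.** Choose integers with $l\ll b_0\ll b\ll r$. Mark each integer with probability $1/b_0$, independently of the others and of $X$. Consecutive marks $t_1<t_2$ with $4l+1<t_2-t_1\le b$ define a block and its enlargement,
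$$I=\{t:t_1+2l<t<t_2-2l\},\qquad I^+=\{t:t_1+l<t<t_2-l\}.$$
Distinct enlargements are more than $l$ apart. A given integer lies in no block with probability at most $(4l+1)/b_0+2(1-1/b_0)^{\lfloor b/2\rfloor}\to0$.

Fix the marks and set
$$\zeta_I=k^{-1/2}s^\top\sum_{t\in I}(H_t-EH_t).$$
This is a function of $X_{I^+}$. It satisfies $E\zeta_I=0$ and $|\zeta_I|\le Cb/\sqrt k\le1/2$. By Lemma 2(3), $E\zeta_I^2\le C|I|/n$.

For an interval $\Delta$ with $|\Delta|\le2n$, let $\mathcal I(\Delta)$ be the family of blocks with $\operatorname{dist}(I^+,\Delta)\le l$. There are at most $n$ of them, with total length at most $3n$. Put
$$\Lambda_\Delta=\prod_{I\in\mathcal I(\Delta)}(1+\zeta_I).$$
Let $\nu$ be the joint law of $(X_{I^+})_{I\in\mathcal I(\Delta)}$, and let $\nu^\otimes$ be the product of its marginals. Define $\omega_\Delta=d(\nu\wedge\nu^\otimes)/d\nu\in[0,1]$ and the subprobability measure $P^\Delta=\omega_\Delta P$. Since $(1+\zeta)^4\le1+4\zeta+9\zeta^2$ for $|\zeta|\le1/2$,
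$$\|P^\Delta-P\|\le C\delta,\qquad\int\Lambda_\Delta^4\,dP^\Delta\le\int\Lambda_\Delta^4\,d\nu^\otimes\le\prod_I(1+9E\zeta_I^2)\le C. \tag{7}$$
Let $\mu_\Delta$ be the marginal of $\Lambda_\Delta P^\Delta$ on the coordinates in $\Delta$, averaged over the marks. This construction commutes with shifts.

**Step 2: approximate consistency and independence.** Let $\Delta_1,\Delta_2\subset\Delta$ be intervals at distance at least $5b$. Either may be empty, with $\mu_\emptyset=1$. We claim that
$$\big\|\mu_\Delta|_{\Delta_1\cup\Delta_2}-\mu_{\Delta_1}\otimes\mu_{\Delta_2}\big\|\le C\sqrt\delta. \tag{8}$$

Fix the marks. Let $\bar\Delta_i$ be the smallest interval containing $\Delta_i$ and all $I^+$ with $I\in\mathcal I(\Delta_i)$. Let $\mathcal J=\mathcal I(\Delta)\setminus(\mathcal I(\Delta_1)\cup\mathcal I(\Delta_2))$. The intervals $\bar\Delta_1$, $\bar\Delta_2$ and $I^+$ for $I\in\mathcal J$ are pairwise more than $l$ apart.

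On their union, compare the marginal $\nu_1$ of $P^\Delta$ with
$$\nu_2=P^{\Delta_1}|_{\bar\Delta_1}\otimes P^{\Delta_2}|_{\bar\Delta_2}\otimes\bigotimes_{I\in\mathcal J}P|_{I^+}.$$
Both are within $C\delta$ of the marginal of $P$. By (7) and the product form of $\nu_2$, the second moment of $\Lambda_\Delta$ is bounded under both. The Cauchy–Schwarz inequality gives
$$\|\Lambda_\Delta\nu_1-\Lambda_\Delta\nu_2\|\le\Big(\int\Lambda_\Delta^2\,d(\nu_1+\nu_2)\Big)^{1/2}\|\nu_1-\nu_2\|^{1/2}\le C\sqrt\delta .$$
Under $\nu_2$ the factors indexed by $\mathcal J$ integrate to one. This proves (8) for fixed marks.

The measure attached to $\Delta_i$ depends only on the marks within distance $2b$ of $\Delta_i$. These two sets of marks are independent, so averaging proves (8).

In particular, $\mu_\Delta$ has mass $1+O(\sqrt\delta)$. From now on we normalize it to mass one, which preserves (8).

**Step 3: exact stationarity.** Let $\mu=\mu_{[1,2n]}$. By (8), the marginals of $\mu$ on its first and last $2n-1$ coordinates differ, after a shift, by at most $C\sqrt\delta$.

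Construct a one-sided sequence as follows. Start with a draw from $\mu$. Draw each further coordinate from the conditional $\mu$-law of the last coordinate given the preceding $2n-1$. Kernels contract total variation. By induction, the window of length $2n$ starting at position $i$ therefore has law within $Ci\sqrt\delta$ of $\mu$.

Now cut $\mathbb Z$ independently at each site with probability $n^{-13/4}$. Fill each segment of length at most $L_n$ with the beginning of an independent copy of the one-sided sequence. Fill longer segments with zeros. Choose $L_n$ so large that a given site lies in a longer segment with probability at most $n^{-3}$.

The resulting process $X^\circ$ is stationary and finitely dependent. A window of length $2n$ contains a cut with probability at most $2n^{-9/4}$. Its mean distance from the preceding cut is at most $n^{13/4}$. Hence its law differs from $\mu$ by at most
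$$C\big(n^{-9/4}+n^{13/4}\sqrt\delta+n^{-3}\big)=o(n^{-2}).$$

**Step 4: the tail process.** Let $X^R$ have law $R_{n,s}$ and be independent of $X^\circ$. Let $P_{n,s}$ be the law of
$$X^\circ_t1\{|X^\circ_t|\le L'\}+X^R_t1\{|X_t^R|>L'\},$$
where $L'$ is so large that this differs from $X_t^\circ$ with probability at most $n^{-4}$.

This process is stationary and finitely dependent. It differs from $X^R$ by at most $2L'$ in each coordinate, so it is regularly varying with the same tail process. By Steps 2 and 3,
$$\|P_{n,s}|_\Delta-\mu_\Delta\|=o(n^{-2})\quad\text{uniformly for }|\Delta|\le2n. \tag{9}$$

**Step 5: properties 1 and 4.** By (8) and (9), $\beta_n'(5b)=o(n^{-2})$. This gives (M1), since $b=o(r)$.

For $|\Delta|\le3r$, let $\Delta^+$ be $\Delta$ widened by $2b$ on each side. For all marks and large $n$,
$$|\Lambda_\Delta-1|\le2\sum_{I\in\mathcal I(\Delta)}|\zeta_I|\le Ck^{-1/2}(N_{\Delta^+}+1)\le Cr/\sqrt k\to0. \tag{10}$$
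Together with (7) and (9), this gives (M2).

Next take $\Delta=[1-l,r+l]$ and apply (7), (9) and (10) to the function $\sum_{t=1}^ra_t(u)$, where $u\ge u_n$. We obtain
$$r\,|(E_{n,s}-E)a_0(u)|\le Ck^{-1/2}E[N_{[1,r]}(u)N_{\Delta^+}]+o(rn^{-2}).$$
Split the expectation according to whether $N_{\Delta^+}\le L$. By Lemma 2(1) and Cauchy–Schwarz, it is at most
$$Lrv(u)+Cr\sqrt{v(u)\,v_n(\eta_L+o(1))}.$$
Thus, when $nv(u)\ge c$,
$$\frac{n|(E_{n,s}-E)a_0(u)|}{\sqrt{nv(u)}}\le CL\sqrt{v(u)/v_n}+C\sqrt{\eta_L}+o(1).$$
Letting $n$, then $\bar x$, then $L$ tend to infinity proves property 4.

**Step 6: properties 2 and 3.** It suffices to argue along convergent sequences $s=s_n$ and $x_n\to x$. Let $\Delta=[1-l,n+l]$, and work under the product of $P$ and the law of the marks.

The union of the blocks in $\mathcal I(\Delta)$ differs from $[1,n]$ by a set of expected size $o(n)$. By Lemma 2(3),
$$\sum_I\zeta_I-s^\top S_n\to0\ \text{ in }L^2,\qquad\operatorname{Cov}(S_n)\to\Sigma .$$
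For fixed marks, $\sum_IE\zeta_I^2$ differs from $\operatorname{Var}(\sum_I\zeta_I)$ by $O(n^2\beta(l))$. Hence $\sum_IE\zeta_I^2-s^\top\Sigma s\to0$ in probability.

Under $\nu^\otimes$, the variance of $\sum_I\zeta_I^2$ is $O(b^2/k)\to0$. Since $\|\nu-\nu^\otimes\|\to0$, it follows that $\sum_I\zeta_I^2-s^\top\Sigma s\to0$ in probability. Also $\max_I|\zeta_I|\to0$, and $\omega_\Delta\to1$ in probability. Expanding the logarithm gives
$$\mathcal L_n:=\omega_\Delta\Lambda_\Delta=\exp\big(s^\top S_n-\tfrac12s^\top\Sigma s\big)+o_P(1). \tag{11}$$

By (7), $\mathcal L_n$ is bounded in $L^4$. The exponential in (11) is tight and is a function of $X_\Delta$. On the event that it is below a fixed constant, (11) therefore holds in $L^1$. Consequently (11) also holds for $E[\mathcal L_n\mid X_\Delta]$. Up to a factor $1+o(1)$, this is the density of $\mu_\Delta$ with respect to $P$. Property 2 follows from (9).

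Finally, $|\mathbb G_n|\le Cn$, so (9) gives
$$nk^{-1/2}(E_{n,s}-E)a_0(u_n(x_n))=E_{n,s}\mathbb G_n(a,x_n)=E[\mathcal L_n\mathbb G_n(a,x_n)]+o(1).$$
By Lemma 2(3) and Hölder's inequality, the product on the right is bounded in $L^{4/3}$. By Lemma 3 and (11), its mean tends to
$$E\big[e^{s^\top S-s^\top\Sigma s/2}\,\mathbb G(a,x)\big]=\operatorname{Cov}(\mathbb G(a,x),S)\,s.$$
This is property 3. ∎

## 6. Proof of the lower bound

Fix $J$ and $s_0$. Apply Proposition 4 with $S=S^J$, so that $\Sigma=V_J^{-1}$. By (A4), we may choose $R_{n,s}$ with $\psi(R_{n,s})=\psi+s/\sqrt k$. Then $P'=P_{n,s}$ has exactly this parameter value. It remains to check (M3).

Let $c_{n,i}\to0$ be the coefficients that (A3) provides for $P$. Put $c'_i=c_{n,i}+M_is/\sqrt k$, with $M_i$ from (4), and define
$$\mathcal E_n(u)=\sqrt{nv'(u)}\,\Big|\psi_n'(u)-\psi-\frac s{\sqrt k}-\sum_ic_i'\big(v'(u)/v_n\big)^{\rho_i}\Big| .$$
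We claim that
$$\limsup_n\sup_{|s|\le s_0}\sup_{u\ge u_n}\mathcal E_n(u)\le s_0\,(\operatorname{tr}V_{\rm emp})^{1/2}\,\|S^J-S^\infty\|_{L^2}. \tag{12}$$
Fix $c>0$ and $\bar x<\infty$, and consider three ranges of thresholds.

*First range: $u=u_n(x)$ with $0\le x\le\bar x$.* Property 3, applied to $f$, $g$ and $\chi$, gives uniformly
$$\sqrt k\,(\psi_n'(u)-\psi_n(u))\to\operatorname{Cov}(Z(x),S^J)\,s,\qquad \frac{v'(u)}{v_n}=\frac{v(u)}{v_n}+O(k^{-1/2})\to e^{-x}.$$
By (A3) and (4),
$$\mathcal E_n(u)=e^{-x/2}\,|\operatorname{Cov}(Z(x),S^J-S^\infty)\,s|+o(1).$$
Since $K(x,x)=e^xV_{\rm emp}$, the main term is at most the right side of (12), whatever the value of $\bar x$.

*Second range: $u\ge u_n(\bar x)$ and $nv(u)\ge c$.* By property 1 and Lemma 2(2), $v'(u)/v(u)\to1$ and $E'g_0(u)/v(u)\to Eg(Y)$ uniformly. Comparing with the inequality (M3) for $P$, we get
$$\mathcal E_n(u)\le C\sum_{a\in\{f,g,\chi\}}\frac{n|(E'-E)a_0(u)|}{\sqrt{nv(u)}}+Ce^{-\bar x/2}+o(1).$$
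By property 4, this vanishes as $n\to\infty$ and then $\bar x\to\infty$.

*Third range: $nv(u)<c$.* By property 1, $nv'(u)\le2c$ for large $n$. The norm in the definition of $\mathcal E_n(u)$ is bounded, so $\mathcal E_n(u)\le C\sqrt c$.

Letting $\bar x\to\infty$ and then $c\to0$ proves (12).

By Lemma 1(2), we can let $s_0=s_0(J)\to\infty$ so slowly that the right side of (12) tends to zero as $J\to\infty$. Now let $J$ grow sufficiently slowly with $n$. We obtain a sequence $\varepsilon_n^0\to0$ and laws $P_{n,s}$, where we take $P_{n,0}=P$. For every fixed $s\in\mathbb R^p$ and large $n$, they satisfy
$$P_{n,s}\in\mathcal P_n(\varepsilon_n^0),\qquad\psi(P_{n,s})=\psi+s/\sqrt k,$$
$$\log\frac{dP_{n,s}}{dP}=s^\top S_n-\tfrac12s^\top V_*^{-1}s+o_P(1),\qquad S_n\Rightarrow N(0,V_*^{-1}).$$

This is a locally asymptotically normal family with information $V_*^{-1}$. We apply the Hájek–Le Cam theorems (van der Vaart and Wellner 1996, Theorems 3.11.2 and 3.11.5). The first shows that every estimator regular along this family has $N(0,V_*)$ as a convolution factor of its limit law. The second shows that, for every estimator,
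$$\sup_{\mathcal S\text{ finite}}\ \liminf_n\ \max_{s\in\mathcal S}E_{n,s}\,\ell\big(\sqrt k(T_n-\psi(P_{n,s}))\big)\ge\int\ell\,dN(0,V_*).$$
Since $\mathcal P_n(\varepsilon)$ increases with $\varepsilon$, Theorem 1(a) follows. ∎

## 7. Proof of Theorem 2

Put $\mathcal G=\exp\int\log D_\chi\,d\kappa$. It is positive by the proof of Lemma 1(3). For $1<c\le2$, let $\tau=\alpha\log c$, and take $f=1\{|y_0|>c\}$, $g=\chi$ and $q=0$. Then $\psi=e^{-\tau}$ and $\tilde\varphi(y)=\tilde\chi(y-\tau)-e^{-\tau}\tilde\chi(y)$. Hence
$$D=|e^{-\tau z}-e^{-\tau}|^2D_\chi=e^{-\tau}|1-e^{-\tau z}|^2D_\chi .$$
The function $\log|1-e^{-\tau z}|$ is bounded and harmonic on $\Re z>1/2$, so its $\kappa$-mean is its value at $z=1$. The bound (2) for $\psi$ is therefore $e^{-\tau}(1-e^{-\tau})^2\mathcal G$.

**Attainment.** Condition (M3′) implies (M3) for this $\psi$. By Section 4 and the delta method, $-\log T_{n,J}/\log c$ is a uniformly asymptotically normal estimator of the tail index, with a uniformly consistent bootstrap. As $J\to\infty$, its variance tends to
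$$\alpha^2\mathcal G\Big(\frac{\sinh(\tau/2)}{\tau/2}\Big)^2 .$$
This tends to $\alpha^2\mathcal G$ as $c\downarrow1$. A diagonal choice of $c$ and $J$ attains the bound.

**Lower bound.** Put $Z_\chi(x)=e^x\mathbb G(\chi,x)$, so that $Z(x)=e^{-\tau}(Z_\chi(x+\tau)-Z_\chi(x))$. Let $S=-\tau e^{-\tau}S^\infty$ and $m(x)=\operatorname{Cov}(Z_\chi(x),S)$. By Lemma 1(2), $m(x+\tau)-m(x)=-\tau$ for all $x\ge0$, and $\operatorname{Var}S\to1/\mathcal G$ as $\tau\to0$.

By the analogue of (3),
$$\operatorname{Var}(Z_\chi(x+y)-Z_\chi(x))=e^x\operatorname{Var}(Z_\chi(y)-Z_\chi(0)),$$
and the last variance tends to zero with $y$. Writing $y$ as a multiple of $\tau$ plus a remainder, we conclude that
$$\sup_{x\ge0,\ 0\le y\le\alpha\log2}e^{-x/2}\,|m(x+y)-m(x)+y|\to0\qquad(\tau\to0). \tag{13}$$
By Cauchy–Schwarz, both (13) and $\operatorname{Var}S\to1/\mathcal G$ remain true if $S^\infty$ is replaced by $S^J$ with $J=J(\tau)$ large enough.

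Apply Proposition 4 with this score, taking $R_{n,s}$ to be i.i.d. with Pareto modulus of index $\alpha'=\alpha(1+s/\sqrt k)$. Let $u=u_n(x)$, $1\le c'\le2$ and $y=\alpha\log c'$. Property 3 gives, locally uniformly in $x$,
$$\sqrt k\Big(\frac{v'(c'u)}{v'(u)}-\frac{v(c'u)}{v(u)}\Big)\to se^{-y}\big(m(x+y)-m(x)\big).$$
On the other hand, $\sqrt k\,\big((c')^{-\alpha'}-(c')^{-\alpha}\big)\to-sye^{-y}$.

So in the first range of Section 6, the normalized error in (M3′) is asymptotically at most $s_0$ times the supremum in (13). In the second range it is negligible by property 4, applied to $\chi$ at $u$ and at $c'u$. In the third range it is negligible because both terms in (M3′) lie in $[0,1]$.

Diagonalizing as $\tau\to0$ gives a locally asymptotically normal family inside the model, with information $1/\mathcal G$ and parameter $\alpha+\alpha s/\sqrt k$. The Hájek–Le Cam theorems give the bound $\alpha^2\mathcal G$. ∎

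## References

- Basrak, B. and Segers, J. (2009). Regularly varying multivariate time series. *Stochastic Process. Appl.* 119.
- Beirlant, J., Bouquiaux, C. and Werker, B. (2006). Semiparametric lower bounds for tail index estimation. *J. Statist. Plann. Inference* 136.
- Bücher, A. and Jennessen, T. (2020). Method of moments estimators for the extremal index of a stationary time series. *Electron. J. Stat.* 14.
- Cissokho, Y. and Kulik, R. (2021). Estimation of cluster functionals for regularly varying time series: sliding blocks estimators. *Electron. J. Stat.* 15.
- Cissokho, Y. and Kulik, R. (2022). Estimation of cluster functionals for regularly varying time series: runs estimators. arXiv:2109.02164.
- Davis, R. and Mikosch, T. (2009). The extremogram: a correlogram for extreme events. *Bernoulli* 15.
- Davis, R., Mikosch, T. and Cribben, I. (2012). Towards estimating extremal serial dependence via the bootstrapped extremogram. *J. Econometrics* 170.
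- Drees, H. (2001). Minimax risk bounds in extreme value theory. *Ann. Statist.* 29.
- Drees, H. (2011). Bias correction for estimators of the extremal index. arXiv:1107.0935.
- Drees, H. (2015). Bootstrapping empirical processes of cluster functionals with application to extremograms. arXiv:1511.00420.
- Drees, H. and Huang, X. (1998). Best attainable rates of convergence for estimators of the stable tail dependence function. *J. Multivariate Anal.* 64.
- Drees, H., Janßen, A. and Neblung, S. (2021). Cluster based inference for extremes of time series. arXiv:2103.08512.
- Drees, H. and Neblung, S. (2021). Asymptotics for sliding blocks estimators of rare events. *Bernoulli* 27.
- Drees, H. and Rootzén, H. (2010). Limit theorems for empirical processes of cluster functionals. *Ann. Statist.* 38.
- Eberlein, E. (1984). Weak convergence of partial sums of absolutely regular sequences. *Statist. Probab. Lett.* 2.
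- Helson, H. and Lowdenslager, D. (1958). Prediction theory and Fourier series in several variables. *Acta Math.* 99.
- Hsing, T. (1991). On tail index estimation using dependent data. *Ann. Statist.* 19.
- Kulik, R., Soulier, P. and Wintenberger, O. (2019). The tail empirical process of regularly varying functions of geometrically ergodic Markov chains. arXiv:1511.04903.
- Planinić, H. and Soulier, P. (2018). The tail process revisited. arXiv:1706.04767.
- Sun, J. and Samorodnitsky, G. (2019). Multiple thresholds in extremal parameter estimation. *Extremes* 22.
- van der Vaart, A. and Wellner, J. (1996). *Weak Convergence and Empirical Processes.* Springer.
- Wiener, N. and Masani, P. (1957). The prediction theory of multivariate stochastic processes, I. *Acta Math.* 98.
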